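\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
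\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Global solutions by high mode conservative noise for focusing and supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear Schr\"odinger equation on $\R^d$ with a real Gaussian potential, white in time and stationary in space, in Stratonovich form. This noise conserves the mass along every path. We show that, if its intensity is large and its correlation length is short, data of any prescribed size generate global solutions with probability as close to one as desired. The result covers the mass-critical and intercritical powers in every dimension, and all larger odd integer powers. In particular, mollified space-time white noise, of any amplitude in dimension one and of small amplitude in dimension two, prevents blow-up with probability tending to one as the mollification scale tends to zero. This confirms a numerical prediction going back to Debussche and Di Menza. The main tool is a global-in-time dispersive estimate for high moments of the linear stochastic equation, with an optimal and accelerated decay rate, which follows from It\^o's formula for a modified mass.
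\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Since the simulations of Debussche and Di Menza \cite{DDM}, it has been expected that a sufficiently rough random potential stops the collapse of focusing waves. The model in question is
\begin{equation}\label{SNLS}\tag{SNLS}
\begin{cases}
i\,\dd u+\big(\Delta u+\lambda|u|^{2\sigma}u\big)\,\dd t=\sqrt{\nu}\,u\circ\dd W\quad\text{on }\R^d,\\
u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $\lambda=\pm1$, $\nu>0$, and $W$ is a \emph{real-valued} Wiener process depending on the space variable. It describes, for instance, thermal fluctuations in molecular aggregates \cite{Bang}. Such a noise is called \emph{conservative}, because the mass $\|u_t\|_{L^2}^2$ is almost surely constant.

Without noise, solutions can blow up in finite time when $\lambda=1$ and $\sigma\geq2/d$. It was observed in \cite{DDM} for $d=1$, and in \cite{BDD} for $d=2$, that the singularity no longer forms when $\partial_tW$ is a fine discretization of space-time white noise; see also \cite{dBDD} and the introductions of \cite{dBD05,MRY,SZZ}. To our knowledge this has not been proved. Nor was it known whether \emph{any} real noise in \eqref{SNLS} prevents the blow-up of large solutions with high probability. The available rigorous results mostly point in the opposite direction, see Subsection \ref{ss:literature}.

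In this paper we answer both questions. We use stationary noises with covariance
\begin{equation}\label{eq:cov}
\EE[W_t(x)W_s(x')]=(t\wedge s)\,R\big(n(x-x')\big),\qquad R(0)=1,
\end{equation}
where $R$ is a fixed Schwartz function. Thus $\nu$ is the intensity of the noise and $n$ is its typical frequency. For energy-critical and supercritical powers, we let $W$ depend on only two of the $d$ coordinates.

\begin{theorem}[Global solutions by conservative noise -- Informal statement]\label{informal1}
Let $\sigma\geq2/d$. Assume that $\sigma<2/(d-2)_+$ and $s=1$, or that $\sigma\in\N$ and $s$ is large enough. For all $M>0$ and $\varepsilon\in(0,1)$ there are $\nu$ and $n$ such that, whenever
\[
\|u_0\|_{H^s(\R^d)}\leq M,
\]
the solution to \eqref{SNLS} is global with probability at least $1-\varepsilon$.

If $d=1$, one can take for $\sqrt\nu\,\partial_tW$ a space-time white noise of any fixed amplitude, mollified at any sufficiently small spatial scale. If $d=2$, the same holds for every sufficiently small amplitude.
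\end{theorem}

The precise versions are Theorem \ref{thm:main} and Corollary \ref{cor:white}. They give an explicit bound on the probability of blow-up, and show that the global solutions are asymptotically linear. Theorem \ref{thm:scaling} shows that $\nu$ can be chosen independently of $\varepsilon$, and that for fixed large $\nu$ the solutions converge as $n\to\infty$ to that of a deterministic \emph{damped} equation.

Since no mass is lost, this damping can only come from spreading. Our second result quantifies the spreading for the linear equation.

\begin{theorem}[Enhanced dispersion by conservative noise -- Informal statement]\label{informal2}
Let $b,q\in[2,\infty)$ and $\beta=d(\frac12-\frac1q)$. Let $W$ satisfy \eqref{eq:cov} on $\R^d$, with $\nu/n^2$ sufficiently small. Then the solution to \eqref{SNLS} with $\lambda=0$ satisfies, for all $t>0$,
\[
\big(\EE\|u_t\|_{L^q}^b\big)^{1/b}\leq C\min\Big\{t^{-\beta}\|u_0\|_{L^{q'}},\ (1+Nt)^{-3\beta/2}\|u_0\|_{H^\beta}\Big\},
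\]
where $N=\min\{\nu,(\nu n^2)^{1/3}\}$ and $C$ does not depend on $\nu$, $n$ or $t$.
\end{theorem}

The first bound says that the free dispersive estimate survives, although the potential may be large and decays neither in space nor in time. The second says that the wave disperses within a time of order $1/N$, and afterwards decays faster than a free wave. See Theorem \ref{thm:linear} for the full statement.

\subsection{Blow-up in Schr\"odinger Models and Regularization by Noise}\label{ss:literature}

The deterministic equation is invariant under a scaling that preserves the $\dot H^{d/2-1/\sigma}$-norm. The powers $\sigma=2/d$ and $\sigma=2/(d-2)$ are therefore called mass-critical and energy-critical. In the focusing case with $\sigma\geq2/d$, data with negative energy and finite variance blow up \cite{Glassey,Cazenave}. For some energy-supercritical integer values of $\sigma$, smooth solutions blow up even in the defocusing case \cite{MRRS}. Theorem \ref{informal1} applies to both kinds of singularity.

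The Cauchy theory for conservative noise was developed by de Bouard and Debussche \cite{dBD99,dBD03}. In \cite{dBD05} they proved that, for mass-supercritical powers and smooth, nondegenerate, spatially decaying noise, every nonzero regular and localized datum blows up in arbitrarily short time with positive probability. Blow-up solutions of the mass-critical stochastic equation are constructed in \cite{SuZhang}, and the energy-critical equation is studied in \cite{MR26}. For the cubic equation on $\R^3$, Fan and Wang \cite{FanWang} recently proved that blow-up before a \emph{short} time is exponentially unlikely.

The known results on prevention of blow-up use other perturbations. Barbu, R\"ockner and Zhang \cite{BRZ} treated large \emph{non-conservative} linear noise. Their result was extended to scattering in \cite{HRZ} and to the critical powers in \cite{SZZ}. In these works a decaying geometric Brownian motion appears in front of the nonlinearity, and this factor is identically one when $W$ is real. Superlinear noise is used in \cite{BFMZ}. White noise dispersion \cite{DT} does conserve the mass, but it replaces the principal part of the equation.

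On the linear side, global dispersive bounds were obtained by Fan and Xu \cite{FanXu} for small, spatially decaying noise in $d\geq3$; see also \cite{BS} for localized Markovian potentials. For stationary noise the linear equation is the It\^o--Schr\"odinger model \cite{DP}, and the $t^{3/2}$ spreading of the mean density is classical \cite{JK}. Higher moments and fluctuations are analysed in \cite{GS,GK,BN}, with martingale methods in \cite{GK}. These are limit theorems as $\nu/n^2\to0$, in which the expected number $\nu t$ of scattering events is bounded or grows very slowly. To exclude blow-up forever, we need bounds for a fixed noise that are uniform in time.

\subsection{Strategy of the proof}

\subsubsection{Global solutions by conservative noise (Theorem \ref{thm:main})}

The scheme comes from fluid dynamics. Galeati \cite{Galeati} discovered that the It\^o--Stratonovich corrector of a high mode noise acts as a true dissipation, and Flandoli and Luo \cite{FL} used this to suppress blow-up. Our starting point is the work of Agresti, Butori and Luongo \cite{ABL} on hyperviscous Navier--Stokes equations. They combine linear estimates on the half-line that are uniform in $n$, a cutoff in a time-integrated norm, and a modified energy. For \eqref{SNLS} the corrector is the damping $-\frac\nu2u$, and strong deterministic damping is known to prevent blow-up \cite{OT}. Three obstacles arise.
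\begin{enumerate}
\item (No smoothing.) The noise increases $\EE\|\nabla u_t\|_{L^2}^2$ at a rate of order $\nu n^2$, and there is no viscosity to remove the high frequencies. We therefore close the estimates without derivatives, in the scale-invariant space $L^a(\R_+;L^{2\sigma+2})$ of Cazenave and Weissler \cite{CW}.
\item (No eventual smallness.) The critical Sobolev norm of the solution does not become small. Hence a scaling limit on $[0,T]$ cannot be continued by a small data theorem, and the effect of the noise must be controlled for all times.
\item (No duality.) Theorem \ref{informal2} bounds moments at fixed times, and the $TT^*$ argument does not respect adaptedness. We obtain inhomogeneous Strichartz estimates directly, by conditioning and using a higher moment (Proposition \ref{prop:strichartz}).
\end{enumerate}

\subsubsection{Enhanced dispersion by conservative noise (Theorem \ref{thm:linear})}

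In \cite[Section 6]{ABL}, It\^o's formula is applied to an energy that gives a small weight to high frequencies. The noise sends low frequencies far away. Its It\^o correction is thus charged with the small weight, while the corrector keeps the full one. Hyperviscosity then absorbs the high frequencies.

We transfer this idea to a setting where dispersion replaces hyperviscosity. By Galilean invariance, a frequency shift $n\xi$ becomes a displacement $2nr\xi$ after a time $r$. Normalize $\nu=1$, fix a final time $t$, and consider the modified mass
\[
\Gamma_{t-s}*\big|e^{i(t-s)\Delta}u_s\big|^2(x),\qquad \Gamma_r=e^{1-r}\delta_0+\psi_r,\qquad \|\psi_r\|_{L^\infty}\lesssim n^{-d}r^{-3d/2}.
\]
The Dirac mass is the weight of the part of the wave that will not be scattered, and the flat function $\psi_r$ is the weight of the rest. We choose $\psi_r$ so that the modified mass is a martingale in $s$. This gives an exact formula for the quadratic variation of the wave itself, as an explicit mean plus a fluctuation.

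Moments are then estimated by the Burkholder--Davis--Gundy inequality. Used directly, that inequality loses a constant factor in each unit of time. The key estimate, Lemma \ref{lem:fluct}, shows that the fluctuation carries a factor $n^{-d}$, which absorbs this loss. The outcome is a Volterra inequality with a small integrable kernel, and it closes on the whole half-line.

\subsection{Structure of the paper}
Section \ref{sec:setup} contains the setting and the precise results, and Section \ref{sec:local} the local theory. In Sections \ref{sec:global} and \ref{sec:scaling} we deduce global existence and the scaling limit from the linear estimates. These are proved in Section \ref{sec:linear}, which is independent of Sections \ref{sec:local}--\ref{sec:scaling}. Appendix \ref{app} recalls two martingale inequalities and proves two lemmas used in Section \ref{sec:linear}.

\section{Preliminaries}\label{sec:setup}

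\subsection{Notation}
Fix integers $1\leq D\leq d$ and write points of $\R^d$ as $(x,y)\in\R^D\times\R^{d-D}$. The noise will depend only on $x$. Set
\[
V=\C\ \text{ if }D=d,\qquad V=H^m(\R^{d-D};\C)\ \text{ with a fixed }m>\tfrac{d-D}{2}\ \text{ if }D<d.
\]
Then $V$ is a Hilbert space and an algebra. Its norm is $|\cdot|$, and its scalar product $(\cdot,\cdot)$ is linear in the first argument. We view functions on $\R^d$ as $V$-valued functions of $x$. The symbols $L^q$, $W^{l,q}$, $H^s$ and $\Sch$ denote the Lebesgue, Sobolev and Schwartz spaces of $V$-valued functions on $\R^D$. For energy-subcritical powers, the reader may take $D=d$ throughout.

We write $\|\cdot\|_q$ and $\|\cdot\|_{b,q}$ for the norms of $L^q$ and $L^b(\Omega;L^q)$, also for scalar functions, and $\langle\cdot,\cdot\rangle$ for the $L^2$-pairing. Convolutions and the Fourier transform $\widehat g(\xi)=\int e^{-i\xi\cdot x}g(x)\,\dd x$ act in $x$. The filtered space $(\Omega,\F,(\F_t),\PP)$ satisfies the usual conditions, and a subscript $\F$ indicates progressive measurability. Unless stated otherwise, constants do not depend on $\nu$, $n$, time or the data.

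Let $T_t=e^{it\Delta}$. Since $e^{it\Delta_y}$ is unitary on $V$, the usual proofs give, for $q\in[2,\infty)$,
\begin{equation}\label{eq:free}
\|T_tf\|_q\leq|t|^{-\beta}\|f\|_{q'},\qquad \|T_tf\|_q\lesssim\|f\|_{H^\beta},\qquad\text{where }\beta=D\Big(\frac12-\frac1q\Big),
\end{equation}
as well as the Galilean identity
\begin{equation}\label{eq:galilei}
\big|T_t(e^{i\xi\cdot x}f)(x)\big|=\big|T_tf(x-2t\xi)\big|,\qquad\xi\in\R^D.
\end{equation}

\subsection{Functional Analytic Setup}\label{ss:setup}

\begin{hypothesis}\label{hyp:nonlinearity}
We have $F(u)=\lambda|u|^{2\sigma}u$ with $\lambda=\pm1$ and $\frac2D\leq\sigma<\frac2{(D-2)_+}$, and $k\geq1$ is an integer. Either $D=d$ and $k=1$, or $\sigma\in\N$.
\end{hypothesis}

Every integer $\sigma\geq2/d$ is allowed, with $D=\min\{d,2\}$ and arbitrarily large $k$ and $m$. Since $H^{k+m}(\R^d)\subseteq H^k\subseteq H^{k\wedge m}(\R^d)$, our solutions are then classical in space.

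Whenever the nonlinear equation is considered, we use the exponents
\begin{equation}\label{eq:exponents}
q=2\sigma+2,\qquad\beta=\frac{D\sigma}{2\sigma+2},\qquad\gamma=\frac2\beta,\qquad a=\frac{2\sigma}{1-\beta}.
\end{equation}
The bounds on $\sigma$ say that $2/q\leq\beta<1$, so $2<\gamma\leq q\leq a$ and $H^1\hookrightarrow L^q$. For $r\in\{\gamma,a\}$ define $r_*$ by
\begin{equation}\label{eq:rstar}
\frac1{r_*}=\frac1r+1-\beta=\frac1r+\frac{2\sigma}a .
\end{equation}
Then $1<r_*<r$, $\gamma_*=\gamma'$ and $a_*=a/(2\sigma+1)\geq\gamma'$. We need only two estimates on $F$:
\begin{equation}\label{eq:F}
\|F(u)-F(v)\|_{q'}\lesssim(\|u\|_q+\|v\|_q)^{2\sigma}\|u-v\|_q,\qquad
\|F(u)\|_{W^{k,q'}}\lesssim\|u\|_q^{2\sigma}\|u\|_{W^{k,q}}.
\end{equation}
For $D=d$ and $k=1$ they follow from $|F'(z)|\lesssim|z|^{2\sigma}$ and H\"older's inequality. For $\sigma\in\N$ one uses the algebra property of $V$, the Leibniz rule, H\"older's inequality with each factor in $L^q$, and $\|u\|_{W^{j,q}}\lesssim\|u\|_q^{1-j/k}\|u\|_{W^{k,q}}^{j/k}$.

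\begin{hypothesis}\label{hyp:noise}
Let $\varphi$ be a fixed real Schwartz function on $\R^D$ with $\|\varphi\|_2=1$. For $n>0$ let $\varphi_n=n^{D/2}\varphi(n\,\cdot)$ and
\[
W_t=\sum_{j}e_jB^j_t,\qquad e_j=\varphi_n*h_j,
\]
where $(h_j)$ is an orthonormal basis of $L^2(\R^D;\R)$ and $(B^j)$ are independent real $(\F_t)$-Brownian motions.
\end{hypothesis}

Thus $W=\varphi_n*\mathcal W$, where $\mathcal W=\sum_jh_jB^j$ and $\partial_t\mathcal W$ is a space-time white noise on $\R_+\times\R^D$. The function $J=(2\pi)^{-D}|\widehat\varphi|^2$ is an even probability density, and \eqref{eq:cov} holds with $R=\widehat J$. Parseval's identity gives $\sum_j|\partial^\alpha e_j(x)|^2=\|\partial^\alpha\varphi_n\|_2^2$. Hence, for all integers $l\geq0$,
\begin{equation}\label{eq:HS}
\sum_je_j^2=1,\qquad\sum_j\|e_jv\|_{H^l}^2\leq C_{n,l}\|v\|_{H^l}^2 .
\end{equation}
Parseval's identity and Young's inequality also give, for every integrable $g$, scalar or $V$-valued,
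\begin{equation}\label{eq:bessel}
\sum_j\Big|\int e_jg\,\dd x\Big|^2=\|\varphi_n(-\,\cdot)*g\|_2^2=\int|\widehat g(n\xi)|^2J(\xi)\,\dd\xi\leq\frac{\|\varphi\|_1^2}{n^D}\|g\|_2^2 .
\end{equation}

By the first identity in \eqref{eq:HS}, the It\^o form of \eqref{SNLS} is
\begin{equation}\label{eq:ito}
\dd u=\Big(i\Delta u-\frac\nu2u+iF(u)\Big)\dd t-i\sqrt\nu\sum_je_ju\,\dd B^j .
\end{equation}
We also consider the linear equation with a forcing $G$ in place of $iF(u)$, started from $f$ at time $s$. In mild form it reads
\begin{equation}\label{eq:mild}
v_t=T_{t-s}f+\int_s^tT_{t-t'}\Big(G_{t'}-\frac\nu2v_{t'}\Big)\dd t'-i\sqrt\nu\sum_j\int_s^tT_{t-t'}(e_jv_{t'})\,\dd B^j_{t'} .
\end{equation}
If $G=0$, then by \eqref{eq:HS} this is a linear It\^o equation with bounded coefficients for $T_{-t}v_t$ in $H^l$. So, for $r\in[2,\infty)$ and $\F_s$-measurable $f\in L^r(\Omega;H^l)$, it has a unique solution, which lies in $L^r(\Omega;C([s,T];H^l))$ for all $T>s$. We denote it by $S(t,s)f$. It\^o's formula gives $\|S(t,s)f\|_2=\|f\|_2$ a.s. If $f$ is deterministic, then $S(t,s)f$ is independent of $\F_s$ and has the law of $S(t-s,0)f$.

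\subsection{Main Results}

\begin{definition}
A \emph{local solution} to \eqref{eq:ito} with datum $u_0\in H^k$ is a pair $(u,\tau)$, where $\tau>0$ is a stopping time and $u$ is an adapted process with paths in $C([0,\tau);H^k)$, such that a.s.\ \eqref{eq:mild} holds in $H^{-1}$ for all $t<\tau$, with $v=u$, $s=0$, $f=u_0$ and $G=iF(u)$. It is \emph{unique} if every other local solution $(u',\tau')$ coincides with it on $[0,\tau\wedge\tau')$ a.s.
\end{definition}

Throughout, $u_0$ is deterministic and
\[
N=\min\big\{\nu,(\nu n^2)^{1/3}\big\}.
\]

\begin{theorem}[Global solutions by conservative noise]\label{thm:main}
Assume Hypotheses \ref{hyp:nonlinearity} and \ref{hyp:noise}. There are $\kappa\in(0,1]$ and $C>0$, depending only on $d,D,m,k,\sigma,\varphi$, with the following property. If $0<\nu\leq\kappa n^2$, then for every $u_0\in H^k$ there is a unique local solution $(u,\tau)$ to \eqref{eq:ito} for which
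\begin{equation}\label{eq:main}
\PP(\tau<\infty)+\EE\int_0^\tau\|u_t\|_q^a\,\dd t\leq\frac{C}{N}\|u_0\|_{H^1}^a .
\end{equation}
Moreover, a.s.\ $\|u_t\|_{L^2(\R^d)}=\|u_0\|_{L^2(\R^d)}$ for all $t<\tau$, and
\begin{equation}\label{eq:scattering}
\lim_{T\to\infty}\EE\Big[\one_{\{\tau=\infty\}}\sup_{t\geq T}\|u_t-S(t,T)u_T\|_2^2\Big]=0 ,
\end{equation}
where $u_T$ is understood as $0$ on $\{\tau\leq T\}$.
\end{theorem}

If $1\leq\nu\leq\kappa n^2$, then $N\geq\nu^{2/3}$. So the right-hand side of \eqref{eq:main} tends to zero as $\nu\to\infty$, uniformly on bounded sets of data and in the admissible $n$.

\begin{corollary}[White noise prevents blow-up]\label{cor:white}
Assume Hypothesis \ref{hyp:nonlinearity} with $D\in\{1,2\}$. Let $\vartheta$ be a real Schwartz function with $\int\vartheta=1$, let $\mu>0$, and take the noise
\[
\sqrt\nu\,W=\mu\,n^D\vartheta(n\,\cdot)*\mathcal W .
\]
If $D=2$, assume that $\mu\leq\mu_0$, where $\mu_0>0$ is a constant independent of $u_0$ and $n$. Then, for all $n\geq n_0(\mu)$ and all $u_0\in H^k$,
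\[
\PP(\tau<\infty)\leq C_\mu\,n^{-(D+2)/3}\|u_0\|_{H^1}^a .
\]
\end{corollary}

\begin{proof}
This is Hypothesis \ref{hyp:noise} with $\varphi=\vartheta/\|\vartheta\|_2$ and $\nu=\mu^2\|\vartheta\|_2^2n^D$. The condition $\nu\leq\kappa n^2$ holds for large $n$ if $D=1$, and for $\mu\leq\mu_0:=\sqrt\kappa/\|\vartheta\|_2$ if $D=2$. For $n\geq1$ we have $N\geq c_\mu n^{(D+2)/3}$.
\end{proof}

\begin{theorem}[Scaling limit at fixed intensity]\label{thm:scaling}
Under the same hypotheses, there is $C'>0$ such that the following holds for all $u_0\in H^k$ and $\nu>C'\|u_0\|_{H^1}^a$. The damped equation
\begin{equation}\label{eq:damped}
\partial_tu^{\rm det}=i\Delta u^{\rm det}-\frac\nu2u^{\rm det}+iF(u^{\rm det}),\qquad u^{\rm det}|_{t=0}=u_0,
\end{equation}
has a mild solution in $L^a(\R_+;L^q)$, and the solutions $(u^n,\tau^n)$ constructed in Theorem \ref{thm:main} satisfy
\[
\lim_{n\to\infty}\Big(\PP(\tau^n<\infty)+\EE\int_0^{\tau^n}\|u^n_t-u_t^{\rm det}\|_q^a\,\dd t\Big)=0 .
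\]
\end{theorem}

In the last statement the exponent $q$ is arbitrary.

\begin{theorem}[Enhanced dispersion by conservative noise]\label{thm:linear}
Assume Hypothesis \ref{hyp:noise}. Let $b,q\in[2,\infty)$ and $\beta=D(\frac12-\frac1q)$. There are $\kappa\in(0,1]$ and $C>0$, depending only on $D,b,q,\varphi$, such that for $0<\nu\leq\kappa n^2$ and all $t>0$,
\begin{align}
\|S(t,0)f\|_{b,q}&\leq Ct^{-\beta}\|f\|_{q'},&&f\in L^2\cap L^{q'},\label{eq:disp}\\
\|S(t,0)f\|_{b,q}&\leq C(1+Nt)^{-3\beta/2}\|f\|_{H^\beta},&&f\in H^\beta.\label{eq:enh}
\end{align}
Moreover, for fixed $\nu,t>0$ and $f\in\Sch$,
\begin{equation}\label{eq:linlimit}
\lim_{n\to\infty}\big\|S(t,0)f-e^{-\nu t/2}T_tf\big\|_{b,q}=0 .
\end{equation}
\end{theorem}

The exponent $3\beta/2$ cannot be improved, see Remark \ref{rem:sharp}.

\begin{remark}[Scope of the results]
Corollary \ref{cor:white} concerns white noise with a small-scale cutoff, as do the simulations, where the mesh provides the cutoff. It does not construct a dynamics for $n=\infty$. In that limit the corrector diverges, and by \eqref{eq:main} the solution disperses instantly. The condition $\nu\leq\kappa n^2$ excludes white noise of large amplitude for $D=2$, and white noise for $D\geq3$. We make no claim in these cases. In view of \cite{dBD05}, we do not expect $\PP(\tau=\infty)=1$ in general.
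\end{remark}

\section{Local Well-Posedness Results}\label{sec:local}

In Sections \ref{sec:local}--\ref{sec:scaling} both hypotheses are in force, and the exponents are those of \eqref{eq:exponents}. Our noise does not decay at infinity, so we include the short local theory that we need. For a compact interval $I$ let
\[
\Z^l(I)=C(I;H^l)\cap L^\gamma(I;W^{l,q}),
\]
with the sum of the two norms. A process is called \emph{elementary} if it is a finite sum of terms $\one_E\one_{(s_0,s_1]}f$ with $E\in\F_{s_0}$ and $f\in\Sch$. Such processes are dense in $L^r_\F(\Omega;L^{\tilde r}(\R_+;L^{q'}))$ for $r,\tilde r\in[1,\infty)$.

\begin{lemma}\label{lem:local}
Let $l\geq0$ be an integer, $r\in[2,\infty)$ and $I=[s,s+T]$. Let $f\in L^r(\Omega;H^l)$ be $\F_s$-measurable and $G\in L^r_\F(\Omega;L^{\gamma'}(I;W^{l,q'}))$. Then \eqref{eq:mild} has a unique solution $v\in L^r_\F(\Omega;\Z^l(I))$. It depends continuously on $(f,G)$, and a.s.
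\begin{equation}\label{eq:mass}
\|v_t\|_2^2=\|f\|_2^2+2\Re\int_s^t\langle G_{t'},v_{t'}\rangle\,\dd t',\qquad t\in I.
\end{equation}
There are $C_0$, independent of $\nu$ and $n$, and $T_0=T_0(\nu,n,l,r)>0$ such that, if $T\leq T_0$,
\begin{equation}\label{eq:local}
\|v\|_{L^r(\Omega;\Z^l(I))}\leq C_0\Big(\|f\|_{L^r(\Omega;H^l)}+\|G\|_{L^r(\Omega;L^{\gamma'}(I;W^{l,q'}))}\Big).
\end{equation}
If $D<d$, the same holds with $V$ replaced by $L^2(\R^{d-D})$.
\end{lemma}

\begin{proof}
The pair $(\gamma,q)$ is admissible in dimension $D$ and is not the endpoint. Hence \eqref{eq:free} yields the Strichartz estimate (see \cite[Section 2.3]{Cazenave})
\[
\Big\|T_{\cdot-s}f+\int_s^\cdot T_{\cdot-t'}(G_{t'}+\tilde G_{t'})\,\dd t'\Big\|_{\Z^l(I)}\lesssim\|f\|_{H^l}+\|G\|_{L^{\gamma'}(I;W^{l,q'})}+\|\tilde G\|_{L^1(I;H^l)}.
\]
For the stochastic term we argue as in \cite{BM}. Apply \eqref{eq:BDG2} in $H^l$ to the integrands $T_{-t'}(e_jv_{t'})$, and in $L^\gamma(I;W^{l,q})$ to the integrands $\one_{\{\cdot>t'\}}T_{\cdot-t'}(e_jv_{t'})$. By the homogeneous Strichartz estimate and \eqref{eq:HS}, the last term of \eqref{eq:mild} has norm at most $C(C_{n,l}\nu T)^{1/2}\|v\|_{L^r(\Omega;C(I;H^l))}$ in $L^r(\Omega;\Z^l(I))$.

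So the right-hand side of \eqref{eq:mild} is Lipschitz in $v$, with constant $C\nu T+C(C_{n,l}\nu T)^{1/2}$. Choose $T_0$ so that this is at most $1/2$. The contraction principle gives existence, uniqueness and \eqref{eq:local} for $T\leq T_0$, and longer intervals follow by iteration. For elementary $G$, \eqref{eq:mass} is It\^o's formula for $\|T_{-t}v_t\|_2^2$, since the $e_j$ are real and $\sum_je_j^2=1$. The general case follows by density.
\end{proof}

We write $\I G$ for the solution to \eqref{eq:mild} on $[0,\infty)$ with $s=0$ and $f=0$.

\begin{proposition}\label{prop:uniqueness}
Every local solution to \eqref{eq:ito} is unique.
\end{proposition}

\begin{proof}
Let $(u,\tau)$ and $(u',\tau')$ be local solutions with the same datum. For $L>0$ let $\tau_L$ be the minimum of $\tau$, $\tau'$ and the first time at which $\|u_t\|_{H^1}+\|u'_t\|_{H^1}\geq L$. The process $G=i\one_{[0,\tau_L)}(F(u)-F(u'))$ is bounded in $L^{q'}$. Put $v=\I G$. Before $\tau_L$, the process $z=u-u'-v$ solves \eqref{eq:mild} with zero datum and zero forcing. Gr\"onwall's lemma for $\EE[\one_{\{t<\tau_L\}}\|z_t\|_2^2]$ shows that $z=0$ there. Hence \eqref{eq:F} and H\"older's inequality give, on every interval $I$,
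\[
\|G\|_{L^{\gamma'}(I;L^{q'})}\leq C_L|I|^{1-\beta}\|v\|_{L^\gamma(I;L^q)} .
\]
By \eqref{eq:local}, $v$ vanishes on consecutive intervals of a fixed small length. Thus $u=u'$ on $[0,\tau_L)$, and $\tau_L\uparrow\tau\wedge\tau'$ as $L\to\infty$.
\end{proof}

\section{Global solutions -- Proof of Theorem \ref{thm:main}}\label{sec:global}

Let $\kappa$ be given by Theorem \ref{thm:linear} for $q=2\sigma+2$ and $b=2a$, and assume $\nu\leq\kappa n^2$. For $r\in\{\gamma,a\}$ set
\[
\X_r=L^r_\F(\Omega\times\R_+;L^q).
\]
Since $3\beta r/2\geq3$ and $\beta<1$, integrating \eqref{eq:enh} in time gives
\begin{equation}\label{eq:homog}
\|S(\cdot,0)u_0\|_{\X_r}\lesssim N^{-1/r}\|u_0\|_{H^1}.
\end{equation}
This is the source of smallness. It remains to control the Duhamel term, uniformly in the noise.

\subsection{Strichartz estimates on the half-line}

\begin{proposition}\label{prop:strichartz}
There is $C_1$ such that, for $r\in\{\gamma,a\}$ and all progressively measurable $G$,
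\[
\|\I G\|_{\X_r}\leq C_1\|G\|_{L^r(\Omega;L^{r_*}(\R_+;L^{q'}))}.
\]
\end{proposition}

\begin{proof}
Since $r_*\geq\gamma'$, Lemma \ref{lem:local} and Fatou's lemma reduce the claim to elementary $G$. For $f\in\Sch$ the map $(t,s)\mapsto S(t,s)f$ is continuous with values in $L^b(\Omega;H^1)$, so it has a jointly measurable version. Integrate the equation for $S(\cdot,s)G_s$ in $s$. The stochastic Fubini theorem and uniqueness give
\begin{equation}\label{eq:duhamel}
(\I G)_t=\int_0^tS(t,s)G_s\,\dd s\quad\text{a.s., for each }t.
\end{equation}
Fix $t$, and for $s<t$ define
\[
g_s=(t-s)^{-\beta}\|G_s\|_{q'},\qquad\Lambda_s=\int_0^sg_{s'}\,\dd s',\qquad\zeta_s=\one_{\{g_s>0\}}\frac{\|S(t,s)G_s\|_q}{g_s}.
\]
The variable $G_s$ is $\F_s$-measurable and takes finitely many values. By independence and \eqref{eq:disp}, we have $\EE[\zeta_s^b\,|\,\F_s]\lesssim1$. As $g$ and $\Lambda$ are adapted, it follows that
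\begin{equation}\label{eq:conditioning}
\EE\int_0^t\zeta_s^b\Lambda_s^{r-1}\,\dd\Lambda_s\lesssim\EE\int_0^t\Lambda_s^{r-1}\,\dd\Lambda_s\leq\EE\Lambda_t^r .
\end{equation}
Since $b>r$, H\"older's inequality for the measure $\dd\Lambda$ gives
\begin{align*}
\|(\I G)_t\|_q\leq\int_0^t\zeta\,\dd\Lambda
&\leq\Big(\int_0^t\zeta^b\Lambda^{r-1}\dd\Lambda\Big)^{\frac1b}\Big(\int_0^t\Lambda^{-\frac{r-1}{b-1}}\dd\Lambda\Big)^{\frac{b-1}b}
\lesssim\Big(\int_0^t\zeta^b\Lambda^{r-1}\dd\Lambda\Big)^{\frac1b}\Lambda_t^{1-\frac rb}.
\end{align*}
Raise this to the power $r$ and apply H\"older's inequality on $\Omega$, with exponents $b/r$ and $b/(b-r)$. By \eqref{eq:conditioning},
\[
\EE\|(\I G)_t\|_q^r\lesssim\EE\Lambda_t^r=\EE\Big(\int_0^t(t-s)^{-\beta}\|G_s\|_{q'}\,\dd s\Big)^r .
\]
Finally, integrate in $t$ and apply the Hardy--Littlewood--Sobolev inequality to each path. The required relation between the exponents is \eqref{eq:rstar}.
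\end{proof}

\subsection{The equation with cutoff}

We truncate in a time-integrated norm, as in \cite{dBD99,ABL}. Let $[u]_t=\|u\|_{L^a(0,t;L^q)}$ and $\chi(z)=\min\{1,(2-z)_+\}$. For $\eta>0$ put
\[
G(u)_t=i\,\chi\big([u]_t/\eta\big)F(u_t).
\]

\begin{lemma}\label{lem:cutoff}
There is $C_2$ such that, for all $u,v\in L^a(\R_+;L^q)$, all intervals $I\subseteq\R_+$ and $l\in\{0,k\}$,
\begin{align}
\|G(u)-G(v)\|_{L^{a_*}(\R_+;L^{q'})}&\leq C_2\eta^{2\sigma}[u-v]_\infty,\label{eq:G1}\\
\|G(u)\|_{L^{\gamma'}(I;W^{l,q'})}&\leq C_2\eta^{2\sigma}\|u\|_{L^\gamma(I;W^{l,q})}.\label{eq:G2}
\end{align}
\end{lemma}

\begin{proof}
Let $t_u=\inf\{t:[u]_t\geq2\eta\}$. Then $G(u)$ vanishes after $t_u$, and $[u]_{t_u}\leq2\eta$. So \eqref{eq:G2} follows from \eqref{eq:F}, \eqref{eq:rstar} and H\"older's inequality. For \eqref{eq:G1} we may assume $t_u\leq t_v$. Write
\[
G(u)-G(v)=i\chi([u]/\eta)\big(F(u)-F(v)\big)+i\big(\chi([u]/\eta)-\chi([v]/\eta)\big)F(v).
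\]
The first term is supported in $[0,t_u]$, where both $[u]$ and $[v]$ are at most $2\eta$. It is estimated by \eqref{eq:F}. The second is supported in $[0,t_v]$, and its norm is at most $C\eta^{-1}[u-v]_\infty(2\eta)^{2\sigma+1}$.
\end{proof}

Let $C_0$ and $T_0$ be as in Lemma \ref{lem:local} with $l=k$ and $r=2$. We fix $\eta$ by
\begin{equation}\label{eq:eta}
\max\{C_0,C_1\}\,C_2\,\eta^{2\sigma}=\tfrac12 .
\end{equation}
Note that $\eta$ does not depend on $\nu$, $n$ or $u_0$.

\begin{proposition}\label{prop:cutoff}
Let $u_0\in H^k$. The map $\Psi(u)=S(\cdot,0)u_0+\I G(u)$ is a $\frac12$-contraction of $\X_a$. Its fixed point $u$ has paths in $C([0,\infty);H^k)$, and
\begin{equation}\label{eq:cutoffbound}
\|u\|_{\X_r}\lesssim N^{-1/r}\|u_0\|_{H^1},\qquad r\in\{\gamma,a\}.
\end{equation}
\end{proposition}

\begin{proof}
The contraction property follows from Proposition \ref{prop:strichartz}, \eqref{eq:G1} and \eqref{eq:eta}. So the iterates $u^{(0)}=0$, $u^{(j+1)}=\Psi(u^{(j)})$ converge to $u$ in $\X_a$. Using also \eqref{eq:G2} with $l=0$, we get
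\[
\|u^{(j+1)}\|_{\X_r}\leq\|S(\cdot,0)u_0\|_{\X_r}+\tfrac12\|u^{(j)}\|_{\X_r},\qquad r\in\{\gamma,a\}.
\]
By \eqref{eq:homog}, the iterates satisfy \eqref{eq:cutoffbound} uniformly in $j$.

Next, let $I_\ell=[\ell T_0,(\ell+1)T_0]$ and $c_{j,\ell}=\|u^{(j)}\|_{L^2(\Omega;\Z^k(I_\ell))}$ for $\ell\geq0$, and set $c_{j,-1}=\|u_0\|_{H^k}$. By \eqref{eq:local}, \eqref{eq:G2} and \eqref{eq:eta},
\[
c_{j+1,\ell}\leq C_0\,c_{j+1,\ell-1}+\tfrac12c_{j,\ell}.
\]
Induction on $j$, and for each $j$ on $\ell$, gives $c_{j,\ell}\leq(2C_0)^{\ell+1}\|u_0\|_{H^k}$.

A subsequence of $u^{(j)}$ converges in $L^q$ for almost every $(\omega,t)$, and the $W^{k,q}$-norm is lower semicontinuous on $L^q$. Fatou's lemma therefore yields \eqref{eq:cutoffbound}, and $u\in L^2(\Omega;L^\gamma(0,T;W^{k,q}))$ for all $T$. By \eqref{eq:G2} and Lemma \ref{lem:local}, $u=\Psi(u)$ has a version with continuous paths in $H^k$.
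\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be the fixed point of Proposition \ref{prop:cutoff}, and set
\[
\tau=\inf\{t\geq0:[u]_t>\eta\},\qquad\inf\varnothing=\infty .
\]
Then $\tau>0$, and $G(u)=iF(u)$ on $[0,\tau)$. So $(u,\tau)$ is a local solution, and it is unique by Proposition \ref{prop:uniqueness}. By Markov's inequality,
\[
\PP(\tau<\infty)=\PP([u]_\infty>\eta)\leq\eta^{-a}\|u\|_{\X_a}^a .
\]
Together with \eqref{eq:cutoffbound}, this proves \eqref{eq:main}. Conservation of mass follows from \eqref{eq:mass}, used with the scalar product of $L^2(\R^d)$, because $\Re(iF(u)\overline u)=0$ pointwise.

For $t\geq T$ we have $u_t-S(t,T)u_T=(\I G^T)_t$, where $G^T=\one_{(T,\infty)}G(u)$. Recall that $\gamma>2$. By \eqref{eq:mass}, H\"older's inequality, Proposition \ref{prop:strichartz} and \eqref{eq:G2},
\[
\EE\sup_{t\geq T}\|(\I G^T)_t\|_2^2\leq2\|G^T\|_{L^\gamma(\Omega;L^{\gamma'}(\R_+;L^{q'}))}\|\I G^T\|_{\X_\gamma}\lesssim\|\one_{(T,\infty)}u\|_{\X_\gamma}^2 .
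\]
The last quantity tends to zero as $T\to\infty$, since $u\in\X_\gamma$. Changing $u_T$ on the $\F_T$-measurable event $\{\tau\leq T\}$ does not change $S(\cdot,T)u_T$ outside that event. This proves \eqref{eq:scattering}.
\end{proof}

\section{Scaling limit -- Proof of Theorem \ref{thm:scaling}}\label{sec:scaling}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
We display the dependence on $n$ and take $n\geq\max\{\nu,\sqrt{\nu/\kappa}\}$, so that $N=\nu$. For deterministic $f\in H^1$ and $G\in L^{a_*}(\R_+;L^{q'})$ set
\[
L_n(f,G)=S_n(\cdot,0)f+\I_nG,\qquad L(f,G)_t=e^{-\frac{\nu t}2}T_tf+\int_0^te^{-\frac{\nu(t-s)}2}T_{t-s}G_s\,\dd s .
\]
Taking expectations in \eqref{eq:mild} shows that $L(f,G)=\EE L_n(f,G)$.

\smallskip
\emph{Step 1. (The damped equation.)} By Jensen's inequality and Proposition \ref{prop:cutoff}, the map $v\mapsto L(u_0,G(v))=\EE\Psi_n(v)$ is a $\frac12$-contraction of $L^a(\R_+;L^q)$. By \eqref{eq:free}, its fixed point satisfies
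\[
[u^{\rm det}]_\infty\leq2[L(u_0,0)]_\infty\lesssim\nu^{-1/a}\|u_0\|_{H^1}.
\]
For $C'$ large enough we get $[u^{\rm det}]_\infty\leq\eta/2$. The cutoff is then inactive, and $u^{\rm det}$ solves \eqref{eq:damped}.

\smallskip
\emph{Step 2. (Linear convergence.)} We claim that $L_n(f,G)\to L(f,G)$ in $\X_a$. By \eqref{eq:homog} and Proposition \ref{prop:strichartz}, the linear maps $L_n$ and $L$ are uniformly bounded. So it suffices to treat the pairs $(f,0)$ and $(0,\one_{(s_0,s_1]}f)$ with $f\in\Sch$. For the first, use \eqref{eq:linlimit}, \eqref{eq:enh} and dominated convergence. For the second, \eqref{eq:duhamel} and Minkowski's inequality give
\[
\|(L_n-L)(0,\one_{(s_0,s_1]}f)\|_{\X_a}\leq(s_1-s_0)\|(L_n-L)(f,0)\|_{\X_a}\to0 .
\]

\emph{Step 3. (Conclusion.)} Let $u^n$ be the fixed point of the $\frac12$-contraction $\Psi_n$. Then
\[
\|u^n-u^{\rm det}\|_{\X_a}\leq2\|\Psi_n(u^{\rm det})-u^{\rm det}\|_{\X_a}=2\big\|(L_n-L)\big(u_0,G(u^{\rm det})\big)\big\|_{\X_a}\to0 .
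\]
Since $\{\tau^n<\infty\}\subseteq\{[u^n-u^{\rm det}]_\infty>\eta/2\}$, the theorem follows.
\end{proof}

\section{Enhanced dispersion -- Proof of Theorem \ref{thm:linear}}\label{sec:linear}

In this section only Hypothesis \ref{hyp:noise} is assumed, and $\beta=D(\frac12-\frac1q)$. Both decay estimates are consequences of the following comparison. For $f\in\Sch$ put
\[
\Xi(t)=\min\Big\{\|T_tf\|_q,\ e^{-\nu t/2}\|T_tf\|_q+(\nu n^2t^3)^{-\beta/2}\|f\|_2\Big\}.
\]

\begin{proposition}\label{prop:comparison}
Let $b,q\in[4,\infty)$. There are $\kappa\in(0,1]$ and $C$, depending only on $D,b,q,\varphi$, such that for $0<\nu\leq\kappa n^2$, $f\in\Sch$ and $\alpha\in[0,3\beta/2]$,
\[
\sup_{t>0}t^\alpha\|S(t,0)f\|_{b,q}\leq C\sup_{t>0}t^\alpha\,\Xi(t).
\]
\end{proposition}

We make two reductions, which also apply to \eqref{eq:linlimit}. First, $e^{it\Delta_y}$ is an isometry of $V$ that commutes with the noise. After conjugating by it, we may assume $T_t=e^{it\Delta_x}$. Second, $u(t/\nu,x/\sqrt\nu)$ solves the linear equation with $(\nu,n)$ replaced by $(1,n/\sqrt\nu)$, and the statements are invariant under this change. So in Subsections \ref{ss:modified} and \ref{ss:comparison} we assume $\nu=1$. The condition on the noise then means that $n$ is large.

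\subsection{The modified mass}\label{ss:modified}

For $r>0$ define the probability density
\[
J_r(x)=(2nr)^{-D}J\Big(\frac x{2nr}\Big).
\]
Fix an integer $l>D/2$. For every $v\in H^l$ and $x\in\R^D$,
\begin{equation}\label{eq:shift}
\sum_j|T_r(e_jv)(x)|^2=\big(J_r*|T_rv|^2\big)(x).
\end{equation}
Indeed, for $v\in\Sch$ apply \eqref{eq:bessel} to $g(z)=(4\pi ir)^{-D/2}e^{i|x-z|^2/4r}v(z)$. By \eqref{eq:galilei}, $|\widehat g(n\xi)|=|T_rv(x+2nr\xi)|$, which gives \eqref{eq:shift}. Both sides are continuous in $v\in H^l$, by \eqref{eq:HS} and the Sobolev embedding.

Let $f\in\Sch$ and $u_s=S(s,0)f$. Fix $t>0$ and set, for $0\leq s\leq t$,
\[
w_s=T_{t-s}u_s,\qquad w^j_s=T_{t-s}(e_ju_s),\qquad\rho_s=|w_s|^2 .
\]
Then $w_0=T_tf$ and $w_t=u_t$. All moments of $\sup_s\|w_s\|_{H^l}$ are finite, so the stochastic integrals below are true martingales. By \eqref{eq:mild} and \eqref{eq:shift},
\begin{equation}\label{eq:w}
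\dd w_s=-\frac12w_s\,\dd s-i\sum_jw^j_s\,\dd B^j_s,\qquad\sum_j|w^j_s|^2=J_{t-s}*\rho_s .
\end{equation}
Consequently, at each point $x$,
\begin{equation}\label{eq:rho}
\dd\rho_s=(J_{t-s}*\rho_s-\rho_s)\,\dd s+2\sum_j\Im(w^j_s,w_s)\,\dd B^j_s .
\end{equation}
We write $p=q/2$ and $\|\cdot\|_*=\|\cdot\|_{b/2,p}$. Thus $\|\rho_s\|_*=\|w_s\|_{b,q}^2$ and $D/p'=2\beta$.

\begin{lemma}[Bounded time intervals]\label{lem:short}
Let $b,q\in[2,\infty)$. For all $n>0$ and $0\leq s_0\leq s_1\leq t$,
\begin{equation}\label{eq:short}
\|w_{s_1}\|_{b,q}\leq Ce^{C(s_1-s_0)}\|w_{s_0}\|_{b,q},\qquad C=C(b,q).
\end{equation}
Moreover, \eqref{eq:linlimit} holds.
\end{lemma}

\begin{proof}
By \eqref{eq:w},
\[
w_{s_1}-e^{-(s_1-s_0)/2}w_{s_0}=-i\sum_j\int_{s_0}^{s_1}e^{-(s_1-s)/2}w^j_s\,\dd B^j_s .
\]
Hence \eqref{eq:BDG1} gives
\begin{equation}\label{eq:square}
\big\|w_{s_1}-e^{-(s_1-s_0)/2}w_{s_0}\big\|_{b,q}^2\lesssim\Big\|\int_{s_0}^{s_1}e^{-(s_1-s)}J_{t-s}*\rho_s\,\dd s\Big\|_* .
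\end{equation}
Since $\|J_{t-s}*\rho_s\|_*\leq\|w_s\|_{b,q}^2$, Gr\"onwall's lemma yields \eqref{eq:short}. In particular, for fixed $t$, $\|J_{t-s}*\rho_s\|_*$ is bounded uniformly in $s$ and $n$. By conservation of mass it is also at most $\|J_{t-s}\|_p\|f\|_2^2\lesssim(n(t-s))^{-2\beta}\|f\|_2^2$.

For $q>2$ we have $\beta>0$. Then \eqref{eq:square} with $s_0=0$, $s_1=t$ and dominated convergence prove \eqref{eq:linlimit}.\footnote{The limit \eqref{eq:linlimit} is asserted, here and in Theorem \ref{thm:linear}, only for $q>2$. For $q=2$ it is ruled out by conservation of mass. Section \ref{sec:scaling} uses it with $q=2\sigma+2$.}
\end{proof}

We now define the weight. Let $(r_i)$ be the points of a Poisson process of rate one on $(0,\infty)$, and let $(\xi_i)$ be independent vectors with density $J$, independent of $(r_i)$. For $r\geq1$ let $\Gamma_r$ be the law of
\[
\sum_{1<r_i\leq r}2nr_i\xi_i .
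\]
Separating the event that $(1,r]$ contains no point, we write $\Gamma_r=e^{1-r}\delta_0+\psi_r$, where $\psi_r\geq0$ and $\|\psi_r\|_1\leq1$. The map $r\mapsto J_r$ is continuous in $L^1$. So $\Gamma_r$ is continuously differentiable in total variation, and the forward Kolmogorov equation reads
\begin{equation}\label{eq:kolmogorov}
\partial_r\Gamma_r=J_r*\Gamma_r-\Gamma_r,\qquad\partial_r\psi_r=J_r*\psi_r-\psi_r+e^{1-r}J_r,\qquad\psi_1=0 .
\end{equation}
We leave out the points $r_i\leq1$ because their displacements can be arbitrarily short. The last unit of time will be covered by Lemma \ref{lem:short}. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:kernel}
For all $r\geq1$ and $n>0$, we have $\|\psi_r\|_\infty\lesssim n^{-D}r^{-3D/2}$.
\end{lemma}

\begin{lemma}\label{lem:fluct}
Let $p\in[2,\infty)$, $r>0$ and $v\in H^l$. Let $\psi\geq0$ be bounded, with $\|\psi\|_1\leq1$. Set
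\[
\Phi=\psi*|T_rv|^2,\qquad Q=\sum_j\big|\psi*\big(T_r(e_jv),T_rv\big)\big|^2 .
\]
Then
\begin{align}
\|Q\|_{p/2}&\leq\|\Phi\|_p^2,\label{eq:Q1}\\
\|Q\|_{p/2}&\leq\|\varphi\|_1^2\,n^{-D}\,\|\psi\|_\infty\,\|\Phi\|_p^{2-p'}\,\|v\|_{2p}^{2p'}.\label{eq:Q2}
\end{align}
\end{lemma}

\subsection{Proof of Proposition \ref{prop:comparison}}\label{ss:comparison}

\begin{proof}[Proof of Proposition \ref{prop:comparison}]
Since $q\geq4$, we have $p\geq2$ and $p'\leq2$. Set $Y(s)=\|u_s\|_{b,q}^{2p'}$. In Steps 1--3 we fix $t>2$ and estimate the finite quantity
\[
A=\|\rho_{t-1}\|_*=\|w_{t-1}\|_{b,q}^2 .
\]

\emph{Step 1. (Two consequences of It\^o's formula.)} For fixed $x$ and $0\leq s\leq t-1$, the modified mass $(\Gamma_{t-s}*\rho_s)(x)$ is a bounded quadratic form in $w_s\in H^l$, and the form is $C^1$ in $s$. By \eqref{eq:rho} and \eqref{eq:kolmogorov} its drift vanishes, so it is a martingale. Since $\Gamma_1=\delta_0$, the function $\Phi_s=\psi_{t-s}*\rho_s$ satisfies
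\[
0\leq\Phi_s\leq\Gamma_{t-s}*\rho_s=\EE[\rho_{t-1}\,|\,\F_s].
\]
Conditional expectation is a contraction on $L^{b/2}(\Omega;L^p)$. Therefore
\begin{equation}\label{eq:PhiA}
\|\Phi_s\|_*\leq A,\qquad0\leq s\leq t-1 .
\end{equation}
In the same way, the equation for $\psi_r$ gives
\[
\dd\Phi_s=-e^{-(t-1-s)}J_{t-s}*\rho_s\,\dd s+\dd\M_s,\qquad\M_s=2\sum_j\int_0^s\psi_{t-s'}*\Im(w^j_{s'},w_{s'})\,\dd B^j_{s'} .
\]
As $\Phi_{t-1}=0$, we obtain the identity
\begin{equation}\label{eq:identity}
\int_0^{t-1}e^{-(t-1-s)}J_{t-s}*\rho_s\,\dd s=\psi_t*|T_tf|^2+\M_{t-1}.
\end{equation}

\emph{Step 2. (The mean.)} The left-hand side of \eqref{eq:identity} is exactly the integral in \eqref{eq:square} for $s_0=0$ and $s_1=t-1$. Hence
\[
A\lesssim e^{-t}\|T_tf\|_q^2+\big\|\psi_t*|T_tf|^2\big\|_p+\|\M_{t-1}\|_* .
\]
By Young's inequality, the middle term is at most $\|T_tf\|_q^2$. By Lemma \ref{lem:kernel} it is also at most
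\[
\|\psi_t\|_p\|f\|_2^2\leq\|\psi_t\|_\infty^{1/p'}\|f\|_2^2\lesssim(n^2t^3)^{-\beta}\|f\|_2^2 .
\]
We conclude that
\begin{equation}\label{eq:A1}
A\lesssim\Xi(t)^2+\|\M_{t-1}\|_* .
\end{equation}

\emph{Step 3. (The fluctuation.)} Let $Q_s$ be the function $Q$ of Lemma \ref{lem:fluct} for $r=t-s$, $v=u_s$ and $\psi=\psi_{t-s}$. The corresponding $\Phi$ is $\Phi_s$. By \eqref{eq:BDG1} and Minkowski's inequality,
\[
\|\M_{t-1}\|_*^2\lesssim\int_0^{t-1}\|Q_s\|_{b/4,p/2}\,\dd s .
\]
Lemmas \ref{lem:kernel} and \ref{lem:fluct}, H\"older's inequality on $\Omega$ and \eqref{eq:PhiA} give the two bounds
\[
\|Q_s\|_{b/4,p/2}\leq A^2,\qquad\|Q_s\|_{b/4,p/2}\lesssim n^{-2D}(t-s)^{-3D/2}A^{2-p'}Y(s).
\]
Let $\delta\in(0,1)$. We use the first bound for $s\leq\delta$ and the second for $s>\delta$. Then \eqref{eq:A1} becomes
\[
A\leq C_3\Big(\Xi(t)^2+\sqrt\delta\,A+A^{1-p'/2}\,\Theta(t)^{1/2}\Big),\qquad\Theta(t)=n^{-2D}\int_\delta^{t-1}(t-s)^{-3D/2}Y(s)\,\dd s,
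\]
where $C_3\geq1$ depends only on $D,b,q,\varphi$. Fix $\delta=(2C_3)^{-2}$ and absorb the second term. Then either $A\leq4C_3\Xi(t)^2$ or $A^{p'}\leq16C_3^2\Theta(t)$. By \eqref{eq:short} on $[t-1,t]$, we have $Y(t)\lesssim A^{p'}$. Therefore
\begin{equation}\label{eq:volterra}
Y(t)\lesssim\Xi(t)^{2p'}+n^{-2D}\int_\delta^{t-1}(t-s)^{-3D/2}Y(s)\,\dd s,\qquad t>2 .
\end{equation}

\emph{Step 4. (Conclusion.)} For $t\leq2$ we have $\Xi(t)\geq e^{-1}\|T_tf\|_q$, so \eqref{eq:short} on $[0,t]$ gives $Y(t)\lesssim\Xi(t)^{2p'}$.

Let $\theta=2p'\alpha=D\alpha/\beta\in[0,3D/2]$. If $s\geq t/2$, then $t^\theta s^{-\theta}\leq2^\theta$. If $s\leq t/2$, then $t-s\geq t/2\geq s$, and hence $t^\theta(t-s)^{-3D/2}s^{-\theta}\leq2^\theta s^{-3D/2}$. Since $3D/2>1$,
\[
t^\theta\int_\delta^{t-1}(t-s)^{-3D/2}s^{-\theta}\,\dd s\leq2^{1+3D/2}\int_\delta^\infty s^{-3D/2}\,\dd s\lesssim1 .
\]
For $T<\infty$ the quantity $Y_T^*=\sup_{0<t\leq T}t^\theta Y(t)$ is finite, and \eqref{eq:volterra} gives
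\[
Y^*_T\leq C_4\sup_{t>0}\big(t^\alpha\Xi(t)\big)^{2p'}+C_4n^{-2D}Y^*_T,
\]
with $C_4\geq1$ depending only on $D,b,q,\varphi$. Set $\kappa=(2C_4)^{-1/D}$. If $1\leq\kappa n^2$, the last term is absorbed. It remains to let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
The limit \eqref{eq:linlimit}, for $q>2$, was proved in Lemma \ref{lem:short}. For the two estimates we may assume $b\geq4$. By density and Fatou's lemma, we may also assume $f\in\Sch$.

Let first $q\geq4$. We apply Proposition \ref{prop:comparison} and \eqref{eq:free} three times. The choice $\alpha=\beta$ gives \eqref{eq:disp}. The choice $\alpha=0$ gives $\|S(t,0)f\|_{b,q}\lesssim\|f\|_{H^\beta}$. For $\alpha=3\beta/2$ we have
\[
t^{3\beta/2}\,\Xi(t)\lesssim\big(\nu^{-3\beta/2}+(\nu n^2)^{-\beta/2}\big)\|f\|_{H^\beta}\lesssim N^{-3\beta/2}\|f\|_{H^\beta}.
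\]
The last two choices together prove \eqref{eq:enh}.

For $q=2$, both estimates follow from $\|S(t,0)f\|_2=\|f\|_2$. For $2<q<4$, write $\frac1q=\frac{1-\theta}2+\frac\theta4$, so that $\beta=\theta D/4$. The map $f\mapsto S(t,0)f$ is complex linear, and
\[
[L^2,L^{4/3}]_\theta=L^{q'},\qquad[L^2,H^{D/4}]_\theta=H^\beta,\qquad[L^b(\Omega;L^2),L^b(\Omega;L^4)]_\theta=L^b(\Omega;L^q).
\]
Complex interpolation between the cases $q=2$ and $q=4$ completes the proof.
\end{proof}

\begin{remark}[Optimality of the rate]\label{rem:sharp}
Let $\nu=1$, and fix $n$ and $0\neq f\in\Sch$. Taking expectations in \eqref{eq:rho} shows that $\EE|u_t|^2$ is the convolution of $|T_tf|^2$ with the law of $\sum_{r_i\leq t}2nr_i\xi_i$. Its second moment is therefore $O(t^3)$ for $t\geq1$, and half of the mean mass lies in a ball of radius $O(t^{3/2})$. H\"older's inequality on this ball gives $\|u_t\|_{2,q}\geq c\,t^{-3\beta/2}$, with $c=c(f,n)>0$.
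\end{remark}

\appendix
\section{Technical results}\label{app}

\subsection{Stochastic Integration Toolbox}

We use two forms of the Burkholder--Davis--Gundy inequality. The first is the It\^o isomorphism in UMD spaces \cite{NVW07}, combined with the description of radonifying norms in $L^q$ by square functions. The second is the maximal inequality in spaces of martingale type $2$. Both are reviewed in \cite{NVW15}.

\begin{theorem}
Let $b,q\in[2,\infty)$, and let $(\phi_j)$ be progressively measurable processes. If they take values in $L^q(\R^D;K)$, with $K$ a separable Hilbert space, then
\begin{equation}\label{eq:BDG1}
\Big\|\sum_j\int_0^T\phi_j\,\dd B^j\Big\|_{b,q}^2\leq C_{b,q}\Big\|\sum_j\int_0^T|\phi_j|_K^2\,\dd s\Big\|_{b/2,q/2}.
\end{equation}
If they take values in $E$, where $E$ is a separable Hilbert space or $E=L^\gamma(I;W^{l,q})$ with $\gamma\in[2,\infty)$, then
\begin{equation}\label{eq:BDG2}
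\EE\sup_{t\leq T}\Big\|\sum_j\int_0^t\phi_j\,\dd B^j\Big\|_E^b\leq C\,\EE\Big(\sum_j\int_0^T\|\phi_j\|_E^2\,\dd s\Big)^{b/2},
\end{equation}
with $C$ depending only on $b,\gamma,q,l,D$. In each case the integral exists when the right-hand side is finite.
\end{theorem}

\subsection{Proof of Lemma \ref{lem:kernel}}

\begin{proof}
The Schwartz function $R=\widehat J$ is the characteristic function of an even probability density. So there is $c>0$ such that $|R(\xi)|\leq e^{-c|\xi|^2}$ for $|\xi|\leq1$ and $|R(\xi)|\leq e^{-c}$ for $|\xi|\geq1$. It follows that $\int|R|^K\,\dd\xi\lesssim K^{-D/2}$ for all integers $K\geq1$.

Condition on the Poisson points. Suppose that $K\geq1$ of those in $(1,r]$, say $r_1,\dots,r_K$, are at least $\ell$. By Fourier inversion and H\"older's inequality, the conditional density of $\sum_{1<r_i\leq r}2nr_i\xi_i$ is at most
\[
\int\prod_{i=1}^K|R(2nr_i\xi)|\,\dd\xi\leq\prod_{i=1}^K\Big(\int|R(2nr_i\xi)|^K\dd\xi\Big)^{1/K}\lesssim(n\ell)^{-D}K^{-D/2}.
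\]
With $\ell=1$, this is $O(n^{-D})$ whenever $(1,r]$ contains a point. That proves the lemma for $r\leq2$.

For $r>2$, take $\ell=r/2$ and let $K$ be the number of points in $(r/2,r]$. It is a Poisson variable with mean $r/2$, so $\PP(K<r/4)\leq e^{-c'r}$. Distinguishing the cases $K\geq r/4$ and $K<r/4$, we get
\[
\|\psi_r\|_\infty\lesssim(nr)^{-D}r^{-D/2}+n^{-D}e^{-c'r}\lesssim n^{-D}r^{-3D/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:fluct}}

\begin{proof}
Let $w=T_rv$. The Cauchy--Schwarz inequality and \eqref{eq:shift} give
\[
Q\leq(\psi*|w|^2)\Big(\psi*\sum_j|T_r(e_jv)|^2\Big)=\Phi\,(J_r*\Phi).
\]
Now \eqref{eq:Q1} follows from the inequalities of H\"older and Young. We turn to \eqref{eq:Q2}, assuming $\psi\neq0$.

\smallskip
\emph{Step 1. (Gain from the high frequency of the noise.)} For $x\in\R^D$ let $v^x=T_{-r}\big(\psi(x-\cdot)w\big)\in L^2$. Since $T_r$ is unitary and $\psi$ is real,
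\[
\psi*\big(T_r(e_jv),w\big)(x)=\langle e_jv,v^x\rangle=\int e_j(z)\big(v(z),v^x(z)\big)\,\dd z .
\]
Set $g=|v|^2$ and $P(x,z)=|v^x(z)|^2/\|\psi\|_\infty$. By \eqref{eq:bessel},
\begin{equation}\label{eq:QU}
Q(x)\leq\|\varphi\|_1^2\,n^{-D}\|\psi\|_\infty\,U(x),\qquad U(x)=\int g(z)P(x,z)\,\dd z .
\end{equation}

\emph{Step 2. (The marginals of $P$.)} By unitarity,
\begin{equation}\label{eq:marginal1}
\int P(x,z)\,\dd z=\frac{(\psi^2*|w|^2)(x)}{\|\psi\|_\infty}\leq\Phi(x).
\end{equation}
For the other marginal, suppose first that $\psi$ is a Schwartz function. Fourier inversion gives
\[
v^x(z)=(2\pi)^{-D}\int e^{i\xi\cdot x}\,\widehat\psi(\xi)\,T_{-r}\big(e^{-i\xi\cdot(\cdot)}w\big)(z)\,\dd\xi .
\]
By \eqref{eq:galilei}, the last factor has norm $|v(z-2r\xi)|$. Plancherel's theorem in $x$ yields
\[
\int|v^x(z)|^2\,\dd x=(2\pi)^{-D}\int|\widehat\psi(\xi)|^2g(z-2r\xi)\,\dd\xi .
\]
Both sides are continuous maps from $\psi\in L^2$ to $L^1(\dd z)$. So the identity holds for almost every $z$ for our $\psi$ as well. Since $\|\psi\|_2^2\leq\|\psi\|_\infty$, Minkowski's inequality shows that
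\begin{equation}\label{eq:marginal2}
\tilde g(z):=\int P(x,z)\,\dd x\quad\text{satisfies}\quad\|\tilde g\|_p\leq\|g\|_p .
\end{equation}

\emph{Step 3. (Conclusion.)} Let $U_1(x)=\int g(z)^{p-1}P(x,z)\,\dd z$. By \eqref{eq:marginal2},
\[
\|U_1\|_1=\int g^{p-1}\tilde g\,\dd z\leq\|g\|_p^p .
\]
H\"older's inequality in $z$, with exponent $p-1\geq1$, and \eqref{eq:marginal1} give $U\leq\Phi^{\frac{p-2}{p-1}}U_1^{\frac1{p-1}}$. Since $\frac2p=\frac{p-2}{p(p-1)}+\frac1{p-1}$, H\"older's inequality in $x$ then gives
\[
\|U\|_{p/2}\leq\|\Phi\|_p^{\frac{p-2}{p-1}}\|U_1\|_1^{\frac1{p-1}}\leq\|\Phi\|_p^{2-p'}\|g\|_p^{p'} .
\]
As $\|g\|_p=\|v\|_{2p}^2$, this and \eqref{eq:QU} prove \eqref{eq:Q2}.
\end{proof}

\end{document}
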